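\documentclass{article}
\usepackage[margin=0.9in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\epsilon}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\wL}{\widehat L}
\newcommand{\wS}{\widehat S}

\title{The Limits of Non-convex Robust PCA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Robust PCA fits a rank-$r$ matrix to data under a loss that discounts outliers. It can be non-convex in two ways, through the rank and through the loss. We ask what polynomial time achieves on \emph{every} input when the output may have rank polynomial in $r$, and show that the loss decides the answer.

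For every convex loss of at most quadratic growth, rank $\poly(r,\log n,1/\eps)$ suffices for a $(1+\eps)$-approximation, for matrices and for tensors of any fixed order. For every redescending loss, including $|x|^p$ with $p<1$, no such scheme exists, assuming that sparse noisy parities are pseudorandom. We give a second algorithm that competes with all bounded rank-$r$ matrices under any Lipschitz loss, with additive error $\eps$ per entry and rank $r^{\poly(1/\eps)}$. Under the same assumption, this form of rank bound is necessary, and for the loss behind hard thresholding no constant approximation factor is possible. Finally, a corrupted fraction of order $1/r$, known to be the limit for uniqueness, is also the limit for efficiently finding \emph{any} good decomposition of an incoherent instance.
\end{abstract}

\paragraph{Keywords: }Robust PCA, low-rank approximation, M-estimators, matrix rigidity, hardness of approximation.

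\section{Introduction}

The truncated SVD gives the best rank-$r$ approximation of every matrix in the Frobenius norm. Robust PCA seeks a comparable tool for data in which some entries are grossly wrong. Its recovery guarantees concern inputs $M=L^*+S^*$ with $L^*$ incoherent and $S^*$ sufficiently sparse \cite{CSPW11,CLMW11,HKZ11}. Netrapalli et al.\ \cite{NNS14} showed that alternating rank projections with hard thresholding recovers such a pair at nearly the cost of PCA, provided at most a fraction $1/(512\mu^2r)$ of each row and column is corrupted. They also observed that beyond order $1/r$ the decomposition need not be unique.

Lack of uniqueness does not prevent us from finding a good decomposition. The problem is posed as such a search in \cite[Section 2]{NNS14}, and in practice it is run on data whose incoherence nobody can check. This paper studies the search problem without assumptions on the data. Given $M\in\R^{n\times n}$ and a loss $\rho$, put
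\begin{equation}\label{eq:opt}
\cost(E)=\sum_{i,j}\rho(E_{ij}),\qquad \OPT_r=\inf_{\rank L\le r}\cost(M-L).
\end{equation}
The usual low-rank plus sparse plus noise formulations have this form. Eliminating $S$ from
\begin{equation}\label{eq:pen}
\tfrac12\|M-L-S\|_F^2+\lambda\|S\|_1\qquad\text{or}\qquad \tfrac12\|M-L-S\|_F^2+\lambda\|S\|_0
\end{equation}
gives the Huber loss (soft thresholding) or the loss $\min(x^2/2,\lambda)$ (hard thresholding). These represent the two classical families of robust losses. \emph{Convex} losses bound the influence of an outlier. \emph{Redescending} losses, whose slope tends to zero, remove it.

Problem \eqref{eq:opt} is NP-hard already for $\rho(x)=|x|$ and $r=1$ \cite{GV18}. We therefore allow the output to have rank larger than $r$, and require time polynomial in $n$ for all $r$. In this setting the two families behave differently: the non-convexity of the rank can be overcome on every input, while that of a redescending loss cannot.

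\subsection{Summary of Contributions}

\textbf{Convex losses.} For every convex loss of at most quadratic growth we find a matrix of rank $\poly(r,\log n,1/\eps)$ and cost at most $(1+\eps)\OPT_r$ (Theorem~\ref{thm:convex}). This covers the first problem in \eqref{eq:pen}. It also holds for tensors of any fixed order, a setting raised in \cite{NNS14}.

\textbf{Redescending losses.} For every such loss, the exponent of $r$ in the output rank must tend to infinity as $\eps\to0$ (Theorem~\ref{thm:redesc}). So among the losses $|x|^p$ with $0<p\le2$, a scheme of polynomial rank exists exactly when $p\ge1$.

\textbf{What remains possible without convexity.} For any Lipschitz loss we compete with all \emph{bounded} rank-$r$ matrices, up to an additive $O(\eps)$ per entry, using rank $(2r)^{O(\eps^{-4})}$ (Theorem~\ref{thm:lift}). For the loss $\min(|x|,1)$, an exponent $\Omega(\eps^{-1/3})$ is necessary.

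\textbf{Hard thresholding and the $1/r$ barrier.} For the second problem in \eqref{eq:pen}, no constant factor is achievable at any polynomial rank. Moreover, for incoherent $L^*$ and a corrupted fraction $r^{-1+\delta}$, one cannot find any decomposition of polynomially larger rank and comparable sparsity (Theorem~\ref{thm:sparse}). The exponent of $r$ in the guarantee of \cite{NNS14} is thus optimal for computational reasons too.

The algorithms are unconditional. All lower bounds assume the hardness of sparse learning parity with noise (LPN), stated in Section~\ref{sec:analysis}. The algorithms take polynomial time but are much slower than PCA, and they guarantee a good fit, not recovery.

\paragraph{Overview of our techniques: }
For a convex loss we start from a crude approximation and group rows and columns by the cost of their residuals. In each resulting block, the optimal correction is bounded after a few indices are deleted, and the grouping makes the deletion cheap. A nuclear norm program then does as well as this correction, and its solution can be truncated to low rank.

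For a general loss we relax each entry to a distribution on a grid and constrain the matrices of tail probabilities in a factorization norm. We round all entries with one common threshold. Replacing the threshold by a polynomial keeps the factorization norm, and hence the rank, under control.

The lower bounds use a matrix of noisy parities, which looks random. The \emph{sums} of the same bits form a matrix of very low rank. A convex loss cannot profit from these sums, by Jensen's inequality, but a redescending loss can. For data spread over a long interval, moving the fit a bounded distance is almost free, while a high-order finite difference of the loss is correlated with the parity. A good low-rank fit therefore exists, and finding any fit as good would expose the parities.

\subsection{Related Work}

Refinements of the recovery theory, such as \cite{YPCC16,CFMY21}, keep incoherence and sparsity hypotheses. For arbitrary inputs, the study of \eqref{eq:opt} with provable ratios began with \cite{SWZ17}. In time polynomial in both $n$ and $r$, and with relaxed rank, the best published ratios we know are $\widetilde O(\sqrt r)$ for $\ell_1$ \cite{MW21}, $O(r)$ for the Huber loss \cite{WY23}, and polynomial in $r$ for $\ell_0$ \cite{BKW17} and for $\ell_1$ on tensors \cite{SWZ19b}. The approximation schemes of \cite{BBB19,MW21,CFG24,ABH26} take time at least exponential in a power of $r$. The hardness results of \cite{GV18,BBB19} concern outputs of rank exactly $r$, and \cite{MW21} notes the absence of hardness results for relaxed rank.

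Song, Woodruff and Zhong \cite{SWZ19a} asked which losses admit efficient approximation, and gave conditions under which column subsets achieve a ratio polynomial in $r$. Their algorithm is the first step of ours. Following a crude solution by an additive-error method was used by Woodruff and Yasuda \cite{WY23}, building on \cite{BRW21}, to obtain ratio $1+\eps$ for $\ell_p$ with $2<p<\infty$. Our second algorithm combines level-set lifting \cite{PCBC10} with the polynomial approximation of Lipschitz functions familiar from kernel learning \cite{SSS11}.

Alekhnovich \cite{Ale03} related noisy parities to the hardness of matrix rigidity over $\mathbb F_2$. The real case differs, because robust PCA itself solves the direct real analogue of his problem. The polynomial that agrees with parity on most inputs is due to Daniely \cite{Dan16} in learning theory and to Alman and Williams \cite{AW17} in rigidity. Lemma~\ref{lem:nonrigid} is an adaptation of their idea, to which we add incoherence and row and column bounds. Theorem~\ref{thm:redesc} needs a different construction, since that polynomial is too large on the remaining inputs for losses such as $|x|^{0.9}$. The counting in Lemma~\ref{lem:count} is standard; see \cite{SAJ04}.

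\section{Algorithm}\label{sec:alg}

A \emph{loss} is an even function $\rho:\R\to[0,\infty)$ that is nondecreasing on $[0,\infty)$, vanishes at $0$, and is not identically zero. The \emph{rank} of a tensor of order $q$ is the largest rank of its $q$ unfoldings. This is at most its CP rank, and a tensor of rank $k$ has CP rank at most $k^{q-1}$. Definition \eqref{eq:opt} extends to tensors. We write $\|\cdot\|_\infty$ for the largest absolute entry and $\|\cdot\|_0$ for the number of nonzero entries.

\textbf{Convex case: }Algorithm~\ref{alg:cell} uses the following condition and a known crude approximation.
\begin{enumerate}
\item[(C)] $\rho$ is convex, and $\rho(\lambda x)\le\lambda^2\rho(x)$ for all $\lambda\ge1$ and all $x$.
\end{enumerate}

\begin{fact}[\cite{SWZ19a}]\label{fact:crude}
Let $\rho$ satisfy (C). Given $r$ and a matrix $A$ with $n$ columns and $n^{O(1)}$ rows, a randomized polynomial-time algorithm finds a matrix $A'$ whose columns lie in the span of $r_0=O(r\log n)$ columns of $A$, such that with probability at least $0.99$,
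\[
\cost(A-A')\le K_0\min_{\rank L\le r}\cost(A-L),\qquad K_0=O(r^3).
\]
\end{fact}
The ratio in \cite{SWZ19a} is $O(r\log r)$ times the accuracy of $\rho$-regression times the constant in the $(2r+1)$-term triangle inequality for $\rho$. Under (C), regression is a convex program and that constant is $2r+1$. Repetition makes the failure probability as small as we wish.

\begin{algorithm}[ht]
\caption{CellFit$(M,r,\eps)$: convex losses, tensors of order $q\ge2$}\label{alg:cell}
\begin{algorithmic}[1]
\STATE $X\leftarrow M$.
\FOR{$m=1$ to $q$}
\STATE View the $n$ slices of $X$ along mode $m$ as columns, and replace $X$ by the output of Fact~\ref{fact:crude}.
\ENDFOR
\STATE $R\leftarrow M-X$ and $\eta\leftarrow\cost(R)$. If $\eta=0$, return $X$.
\STATE In each mode, put an index in class $0$ if its slice of $R$ costs at most $\eta/n$, and in class $l\ge1$ if that cost lies in $(2^{l-1}\eta/n,\,2^l\eta/n]$. A \emph{cell} is a product of one nonempty class from each mode.
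\FOR{each cell $G$}
\STATE Let $h>0$ solve $\rho(h)=\eta/|G|$.
\STATE Minimize $\cost(R|_G-Z)$ over $Z\in\R^G$ whose unfoldings all have nuclear norm at most $\Gamma h\sqrt{|G|}$.
\STATE Obtain $Z_G$ by projecting each mode of $Z$ onto the top $T$ singular vectors of that unfolding of $Z$.
\ENDFOR
\STATE Return the better of $X$ and $X+\sum_G Z_G$, where each $Z_G$ is extended by zeros.
\end{algorithmic}
\end{algorithm}

\textbf{General case: }Algorithm~\ref{alg:lift} is for matrices. It uses the factorization norm $\gamma_2(W)$, the minimum of $\max_i\|u_i\|\max_j\|v_j\|$ over representations $W_{ij}=\langle u_i,v_j\rangle$. Its unit ball is described by a semidefinite program. We write $J$ for the all-ones matrix and apply polynomials to matrices entrywise. Put
\[
P_s(w)=\Pr[\Bin(k,w)\ge s]=\sum_{u\ge s}\binom ku w^u(1-w)^{k-u}.
\]

\begin{algorithm}[ht]
\caption{LiftRound$(M,r,B,\eps)$: Lipschitz losses, bounded competitors}\label{alg:lift}
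\begin{algorithmic}[1]
\STATE Set $\tau_l=B(2l/k-1)$ for $0\le l\le k$.
\STATE Over matrices $J=W_0\ge W_1\ge\dots\ge W_k\ge W_{k+1}=0$ (entrywise) with $\gamma_2(W_l)\le\Gamma_1$, minimize
\[
\textstyle\sum_{i,j}\sum_{l=0}^k (W_l-W_{l+1})_{ij}\,\rho(M_{ij}-\tau_l).
\]
\STATE For $s=1,\dots,k$, form $Z_s=B\big(-J+\frac2k\sum_{l=1}^kP_s(W_l)\big)$ and truncate its SVD to rank $T_1$.
\STATE Return the truncated matrix of least cost.
\end{algorithmic}
\end{algorithm}

\textbf{Parameters:} Algorithm~\ref{alg:cell} uses $r_1=r+r_0$, $K=(6K_0)^q$, $\Lambda=2+\log_2n$, and
\[
\delta=\frac{\eps}{10qK\Lambda^q},\qquad \Gamma=4\sqrt{r_1}\,(r_1/\delta)^q,\qquad T=\lceil(q\Gamma/\delta)^2\rceil .
\]
Algorithm~\ref{alg:lift} uses
\[
k=\lceil\eps^{-2}\rceil,\qquad\Gamma_1=(1+r)^k,\qquad\Gamma_2=1+2(1+2\Gamma_1)^k,\qquad T_1=\lceil(\Gamma_2/\eps)^2\rceil .
\]

\textbf{Complexity:} For the algorithms, inputs are rational and $\rho$ can be evaluated to $b$ bits in time polynomial in $b$ and the length of its argument. Both algorithms then consist of polynomially many convex programs and SVDs. These can be solved to exponentially small error in polynomial time, and we treat them as exact. This is harmless for relative error as well: under (C), either $M$ has rank at most $r$ and can be returned, or $\OPT_r$ is at least exponentially small in the input length.

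\section{Analysis}\label{sec:analysis}

We first state the guarantees of the two algorithms. Throughout, $0<\eps<1$.

\begin{theorem}[Convex losses]\label{thm:convex}
Fix $q\ge2$ and a loss satisfying (C). For every $n\times\dots\times n$ tensor $M$ of order $q$, Algorithm~\ref{alg:cell} returns, with probability at least $0.9$, a tensor $\wL$ with
\[
\rank\wL\le\poly(r,\log n,1/\eps),\qquad \cost(M-\wL)\le(1+\eps)\OPT_r .
\]
\end{theorem}

Let $\OPT_{r,B}$ be the infimum in \eqref{eq:opt} restricted to matrices with $\|L\|_\infty\le B$.

\begin{theorem}[Lipschitz losses]\label{thm:lift}
Let $\rho$ be $1$-Lipschitz. For every $M\in\R^{n\times n}$, Algorithm~\ref{alg:lift} returns a matrix $\wL$ with
\[
\rank\wL\le(2r)^{O(\eps^{-4})},\qquad \cost(M-\wL)\le\OPT_{r,B}+3\eps Bn^2 .
\]
\end{theorem}

\textbf{Remark (any fraction of outliers): }Suppose $M=L^*+S^*$ with $\rank L^*\le r$, $\|L^*\|_\infty\le B$ and $\|S^*\|_0\le\alpha n^2$. With the loss $\min(|x|,\tau)$, the output is within $\tau$ of $M$ outside a fraction $\alpha+3\eps B/\tau$ of the entries. No incoherence is needed, and $\alpha$ may be close to $1$.

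The lower bounds concern two further classes of losses.
\begin{enumerate}
\item[(R)] $\rho$ is continuous, and $\rho(x+1)-\rho(x)\to0$ as $x\to\infty$.
\item[(F)] $\rho(2x)/\rho(x)\to1$ as $x\to\infty$.
\end{enumerate}
The losses $|x|^p$ with $0<p<1$ satisfy (R). The Cauchy, Tukey, Welsch and hard-thresholding losses satisfy both conditions. The $\ell_0$ loss satisfies (F). A loss in (R) is uniformly continuous, hence a uniform limit of Lipschitz losses, so Theorem~\ref{thm:lift} extends to it with an exponent depending on $\rho$, $B$ and $\eps$.

We use the sparse LPN assumption in the following form; see \cite{Ale03,ABW10,AK19}. Let $a_1,\dots,a_N$ be independent uniform $t$-subsets of $[d]$. A \emph{noisy parity vector} is obtained by drawing a uniform $z\in\{0,1\}^d$, listing the $N$ signs $(-1)^{\sum_{l\in a_i}z(l)}$, and flipping each independently with probability $\nu$.
\begin{enumerate}
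\item[(H)] For every $\nu\in(0,1/2)$, every sufficiently large $t$ and every constant $c$, the following holds as $d\to\infty$ with $N=\lfloor d^{t/4}\rfloor$. With probability $1-o(1)$ over the sets $a_i$, no circuit of size $d^c$ distinguishes a noisy parity vector from a uniform sign vector with advantage $d^{-c}$.
\end{enumerate}
Known polynomial-time attacks need about $d^{t/2}$ sets, and sum-of-squares lower bounds support this threshold \cite{KMOW17}. Below, an \emph{efficient algorithm} is a randomized polynomial-time algorithm with rational output that succeeds with probability at least $2/3$.

\begin{theorem}[Redescending losses]\label{thm:redesc}
Assume (H), and let $\rho$ satisfy (R). For all $C\ge1$ and $B>0$ there is $\eps>0$ such that no efficient algorithm, given $M$ and $r$, finds $\wL$ of rank at most $r^C$ with
\[
\cost(M-\wL)\le\OPT_{r,B}+\eps n^2 .
\]
The same is true for the goal $\cost(M-\wL)\le(1+\eps)\OPT_r$. For the additive goal with $\rho(x)=\min(|x|,1)$ and $B=1$, one can take $\eps=\Omega(C^{-3})$.
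\end{theorem}

\textbf{Remark (tightness): }The hard inputs have $n$ polynomial in $r$. So Theorem~\ref{thm:redesc} excludes every rank bound of the form $g(\eps)\poly(r,\log n)$, and Theorem~\ref{thm:convex} fails for every loss in (R). For $\min(|x|,1)$, the best exponent of $r$ in Theorem~\ref{thm:lift} lies between $\Omega(\eps^{-1/3})$ and $O(\eps^{-4})$.

The last theorem concerns the model of \cite{NNS14}, which we restate.
\begin{enumerate}
\item[(L)] $L^*$ has rank at most $r$, and the rows of its two matrices of singular vectors have norm at most $\mu\sqrt{r/n}$.
\item[(S)] Every row and column of $S^*$ has at most $\alpha n$ nonzero entries.
\end{enumerate}

\begin{theorem}[Exact sparsity]\label{thm:sparse}
Assume (H), and fix $C\ge1$ and $\delta\in(0,1)$.
\begin{enumerate}
\item[(a)] Suppose we are given $r$, $\alpha\le r^{-1+\delta}$, and a matrix $M\in\{0,\pm1\}^{n\times n}$ that equals $L^*+S^*$ for some pair satisfying (L) with $\mu=\sqrt2$ and (S). No efficient algorithm finds, for all such inputs, matrices $\wL,\wS$ with
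\[
\rank\wL\le r^C,\qquad \|\wS\|_0\le C\alpha n^2,\qquad \|M-\wL-\wS\|_\infty<1 .
\]
\item[(b)] If $\rho$ satisfies (F), no efficient algorithm finds $\wL$ of rank at most $r^C$ with $\cost(M-\wL)\le C\cdot\OPT_r$ for all $M$ and $r$.
\end{enumerate}
\end{theorem}

\textbf{Remark (the threshold $1/r$): }For $\alpha\le1/(1024r)$, the task in (a) is solved by \cite[Theorem 1]{NNS14}, with no loss in rank or sparsity.

\textbf{Remark (rigidity): }Fix $\alpha,\delta>0$. Under (H), Lemmas~\ref{lem:hybrid} and~\ref{lem:nonrigid} show that no polynomial-time test accepts most sign matrices while rejecting all those within $\alpha n^2$ changes of real rank $n^\delta$. This is a natural proofs barrier \cite{RR97} for rigidity over $\R$ at these parameters.

\subsection{Proof Sketch}

We outline the proof of Theorem~\ref{thm:redesc}. Complete proofs of all four theorems are in the appendices.

\textbf{Step I: Build a pseudorandom sign matrix.} Let $\Xi$ be the $N\times N$ matrix whose columns are independent noisy parity vectors for the same sets, with secrets $z_1,\dots,z_N$. Under (H) it looks uniform. Yet the matrix of integers $\ell_{ij}=\sum_{l\in a_i}z_j(l)$ has rank at most $d$, which is about $N^{4/t}$.

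\textbf{Step II: Turn each sign into a data value.} Given an integer $A$ and distinct integers $y_+,y_-\in[-A,A]$, define a random value $Y(b)$ for each sign $b$ as follows. Draw $U$ uniformly from $\{-A,\dots,A\}$, and output $U$ unless $U\in\{y_+,y_-\}$. In that case output $y_-$ if $b=1$ and $y_+$ if $b=-1$. If $b$ is uniform, then so is $Y(b)$.

\begin{lemma}\label{lem:gadget}
Let $\rho$ satisfy (R), and let $t\ge1$ and $B>0$. Let $\ell\sim\Bin(t,1/2)$, and let $b$ be $(-1)^\ell$, flipped independently with probability $1/4$. There are $A,y_+,y_-$ as above, a rational $0<h\le B/(t+1)$, a number $\theta\in[-\frac12,\frac12]$ and $\gamma>0$ such that
\[
\E\,\rho\big(hY(b)-h(\theta+\ell)\big)\le\min_{c\in\R}\E\,\rho(hU-c)-\gamma .
\]
For $\rho(x)=\min(|x|,1)$ and $B=1$, one can take $\gamma=\Omega(t^{-3})$.
\end{lemma}

\textbf{Step III: Compare with random data.} By the lemma, the matrix with entries $hY(\Xi_{ij})$ has a rank-$d$ fit that beats the best constant by about $\gamma$ per entry. If $\Xi$ is replaced by uniform signs, a counting argument shows that no matrix of rank $\sqrt N$ does so. An approximation algorithm would tell the two cases apart.

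\section{Conclusion}

On arbitrary inputs, robust PCA has an approximation scheme of polynomial rank for convex losses and, under sparse LPN, has none for redescending ones. The success of hard thresholding in \cite{NNS14} therefore depends essentially on assumptions about the data.

The classification is not complete. For $|x|^p$ with $0<p<1$ we rule out approximation schemes, but not a constant factor. We have no lower bound for non-convex losses that grow at least linearly. The exponents in Theorem~\ref{thm:convex} are large, and reaching the speed of PCA is open. It would also be valuable to replace the constant sparsity gap in Theorem~\ref{thm:sparse} by a power of $r$.

\appendix

\section{Proof of Theorem~\ref{thm:convex}}

Under (C), $\rho$ is continuous, strictly increasing on $[0,\infty)$ and unbounded. It also satisfies
\begin{equation}\label{eq:tri}
\rho(x+y)\le4\rho\big(\tfrac{x+y}2\big)\le2\rho(x)+2\rho(y).
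\end{equation}
The tensors of rank at most $r$ form a closed set, so an optimal $L^*$ exists. Write $\OPT=\OPT_r$.

We use Auerbach's lemma: every finite-dimensional normed space has a basis of unit vectors whose coordinate functionals have norm one.

\begin{lemma}\label{lem:crude}
If all $q$ calls to Fact~\ref{fact:crude} succeed, then $\rank X\le r_0$ and $\eta\le K\cdot\OPT$.
\end{lemma}
\begin{proof}
Let $X_m$ be the tensor after call $m$, with $X_0=M$. Its mode-$m$ slices are linear combinations of $r_0$ slices of $X_{m-1}$. Hence its mode-$m$ rank is at most $r_0$, and its ranks in the other modes are no larger than before.

Put $c_m=\cost(M-X_m)+\OPT$. By Fact~\ref{fact:crude} and \eqref{eq:tri},
\[
\cost(X_{m-1}-X_m)\le K_0\cost(X_{m-1}-L^*)\le2K_0c_{m-1}.
\]
Using \eqref{eq:tri} again gives $c_m\le(2+4K_0)c_{m-1}\le6K_0c_{m-1}$. Finally, $c_0=\OPT$.
\end{proof}

If $\eta\le\OPT$, then $X$ is already good enough. So we assume $\OPT\le\eta\le K\cdot\OPT$.

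Each mode has at most $\Lambda$ classes. For every class $I$,
\begin{equation}\label{eq:class}
\text{each slice of $R$ indexed by $I$ costs at most }2\eta/|I|.
\end{equation}
For class $0$ this holds because $|I|\le n$. In any other class, the slice costs differ by at most a factor of two and sum to at most $\eta$.

The next lemma exhibits a good feasible point for the program in each cell.

\begin{lemma}\label{lem:feasible}
In each cell $G$, the minimizer $Z$ satisfies $\cost(R|_G-Z)\le\cost\big((M-L^*)|_G\big)+2q\delta\eta$.
\end{lemma}
\begin{proof}
Let $G=I_1\times\dots\times I_q$ and $D=(L^*-X)|_G$. Then $\rank D\le r_1$, and $\cost(D)\le4\eta$ by \eqref{eq:tri}. Let $\bar D$ be the average of $|D|$ over $G$. By convexity, $\rho(\bar D)\le4\rho(h)\le\rho(4h)$, so $\bar D\le4h$.

Consider the span of the mode-$m$ fibers of $D$, normed by the average absolute entry. Let $x_1,x_2,\dots$ be an Auerbach basis of it, and put $s_m(i)=\sum_l|x_l(i)|$. The average of $s_m$ over $I_m$ is at most $r_1$. Every fiber $x$ satisfies $|x(i)|\le s_m(i)\|x\|$. Applying this in one mode after another gives
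\[
|D(i_1,\dots,i_q)|\le s_1(i_1)\cdots s_q(i_q)\,\bar D .
\]
In each mode, delete the indices with $s_m(i)>r_1/\delta$. There are at most $\delta|I_m|$ of them. Let $D'$ equal $D$ where no index is deleted, and $0$ elsewhere.

Then $\rank D'\le r_1$ and $\|D'\|_\infty\le4h(r_1/\delta)^q$. So each unfolding of $D'$ has nuclear norm at most $\sqrt{r_1}\|D'\|_F\le\Gamma h\sqrt{|G|}$, and $D'$ is feasible. The tensor $R|_G-D'$ equals $M-L^*$ where no index is deleted, and equals $R$ elsewhere. By \eqref{eq:class}, the deleted slices cost at most $2q\delta\eta$ in total.
\end{proof}

\begin{lemma}\label{lem:trunc}
In each cell $G$, $\cost(R|_G-Z_G)\le\cost(R|_G-Z)/(1-\delta)+2\delta\eta$.
\end{lemma}
\begin{proof}
For any matrix $W$ with nuclear norm $\|W\|_*$,
\begin{equation}\label{eq:tail}
\sum_{i>T}\sigma_i(W)^2\le\sigma_{T+1}(W)\,\|W\|_*\le\|W\|_*^2/T .
\end{equation}
The $q$ projections are contractions in the Frobenius norm. By the triangle inequality and \eqref{eq:tail},
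\[
\|Z-Z_G\|_F\le q\Gamma h\sqrt{|G|/T}\le\delta h\sqrt{|G|}.
\]
Condition (C) gives $\rho(z)\le\rho(h)(1+z^2/h^2)$ for all $z$. Hence, for all $y$ and $e$,
\[
\rho(y+e)\le(1-\delta)\rho\Big(\frac y{1-\delta}\Big)+\delta\rho\Big(\frac e\delta\Big)\le\frac{\rho(y)}{1-\delta}+\delta\rho(h)\Big(1+\frac{e^2}{\delta^2h^2}\Big).
\]
Sum this over $G$, taking $y$ from $R|_G-Z$ and $e$ from $Z-Z_G$, and use $|G|\rho(h)=\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
There are at most $\Lambda^q$ cells, and they partition the entries. So the output has rank at most $r_0+\Lambda^qT$, which is polynomial in $r$, $\log n$ and $1/\eps$ for fixed $q$. By Lemmas~\ref{lem:feasible} and~\ref{lem:trunc}, its cost is at most
\[
\frac{\OPT+2q\delta\Lambda^q\eta}{1-\delta}+2\delta\Lambda^q\eta\le\Big(\frac{1+\eps/5}{1-\eps/20}+\frac\eps{10}\Big)\OPT\le(1+\eps)\OPT.\qedhere
\]
\end{proof}

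\section{Proof of Theorem~\ref{thm:lift}}

We need some elementary properties of the norm $\gamma_2$ on $n\times n$ matrices. We have $\gamma_2(J)=1$. Tensoring factorizations shows that $\gamma_2$ is submultiplicative under entrywise products. Also $\|W\|_*\le n\gamma_2(W)$, because $\|UV^\top\|_*\le\|U\|_F\|V\|_F$. Finally,
\[
\gamma_2(L)\le\rank(L)\,\|L\|_\infty ,
\]
as one sees by expanding the columns of $L$ in an Auerbach basis of the column space with the maximum norm. The first two properties and the binomial theorem give
\begin{equation}\label{eq:bern}
\gamma_2(P_s(W))\le\big(\gamma_2(W)+\gamma_2(J-W)\big)^k .
\end{equation}
For $w\in[0,1]$ we also have
\begin{equation}\label{eq:var}
\E\,|\Bin(k,w)/k-w|\le\frac1{2\sqrt k}\le\frac\eps2 .
\end{equation}

\begin{lemma}\label{lem:relax}
The optimal value $V$ of the program in Algorithm~\ref{alg:lift} is at most $\OPT_{r,B}+\eps Bn^2$.
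\end{lemma}
\begin{proof}
Let $L$ have rank at most $r$ and $\|L\|_\infty\le B$. Put $X=(J+L/B)/2$ and $W_l=P_l(X)$. These matrices decrease entrywise with $l$. Both $X$ and $J-X$ have $\gamma_2$ norm at most $(1+r)/2$, so \eqref{eq:bern} shows that the $W_l$ are feasible.

Entry $(i,j)$ contributes $\E\,\rho(M_{ij}-\tau_l)$ to the objective, where $l\sim\Bin(k,X_{ij})$. By \eqref{eq:var}, $\E|\tau_l-L_{ij}|\le\eps B$. The claim follows because $\rho$ is $1$-Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Let $W_l$ be the computed solution. For $u$ uniform in $(0,1]$, define
\[
Z^u_{ij}=B\Big(-1+\frac2k\sum_{l=1}^k\mathbf 1[(W_l)_{ij}\ge u]\Big).
\]
By monotonicity, $Z^u_{ij}=\tau_l$ with probability $(W_l-W_{l+1})_{ij}$. Hence $\E_u\cost(M-Z^u)=V$.

Put $s=\lceil uk\rceil$, so that $P_s(w)=\Pr[\Bin(k,w)/k\ge u]$. For $w,w'\in[0,1]$, the indicators $\mathbf 1[w\ge u]$ and $\mathbf 1[w'\ge u]$ differ with probability $|w-w'|$. By \eqref{eq:var},
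\[
\E_u\big|P_s(w)-\mathbf 1[w\ge u]\big|\le\eps/2 .
\]
So each entry of $Z_s-Z^u$ has expected absolute value at most $\eps B$. Some $s$ therefore satisfies $\cost(M-Z_s)\le V+\eps Bn^2$.

By \eqref{eq:bern}, $\gamma_2(Z_s)\le B\Gamma_2$, so $\|Z_s\|_*\le nB\Gamma_2$. By \eqref{eq:tail}, truncation to rank $T_1$ changes $Z_s$ by at most $\eps Bn$ in the Frobenius norm. The absolute changes in the entries thus sum to at most $\eps Bn^2$. Together with Lemma~\ref{lem:relax}, this proves the cost bound. Finally, $\log T_1=O(k^2\log 2r)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:redesc}}

The first two lemmas are also used in Appendix~\ref{app:sparse}. The parameters $t$ and $\nu$ are constants, $d\to\infty$, and $N=\lfloor d^{t/4}\rfloor$. The matrices $\Xi$ and $(\ell_{ij})$ are those of Step~I.

\begin{lemma}\label{lem:hybrid}
Assume (H). For every $\nu$ and all sufficiently large $t$, no polynomial-size circuit distinguishes $\Xi$ from a uniform sign matrix with constant advantage.
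\end{lemma}
\begin{proof}
Such a circuit would have constant advantage for a constant fraction of the choices of $a_1,\dots,a_N$. Fix such a choice, and replace the columns by uniform ones, one at a time. Some step has advantage $\Omega(1/N)$. Fixing the other columns gives a polynomial-size circuit with this advantage on a single noisy parity vector. This contradicts (H).
\end{proof}

\begin{lemma}\label{lem:count}
Fix a finite set $\mathcal Y$ and a function $F:\mathcal Y\times\R\to\R$ such that each $F(y,\cdot)$ is a step function with finitely many pieces. Let $Y\in\mathcal Y^{N\times N}$ have independent uniform entries. With probability $1-o(1)$, every real matrix $Z$ of rank at most $\sqrt N$ satisfies
\[
\frac1{N^2}\sum_{i,j}F(Y_{ij},Z_{ij})\ge\min_{z\in\R}\E\,F(Y_{11},z)-N^{-1/5}.
\]
\end{lemma}
\begin{proof}
Write $Z$ as a product of two factors with $v=2N\lfloor\sqrt N\rfloor$ entries in total. The pieces containing the entries of $Z$ are determined by the signs of $O(N^2)$ quadratic polynomials in these $v$ variables. By Warren's theorem, in the version that allows zero signs \cite{War68,PR93}, $m\ge v$ quadratics in $v$ variables have at most $(O(m/v))^v$ sign patterns. So there are $\exp(O(N^{3/2}\log N))$ patterns. For each pattern, Hoeffding's inequality bounds the failure probability by $\exp(-\Omega(N^{8/5}))$. A union bound finishes the proof.
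\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
Choose a rational $0<h\le\min(1,B/(t+1))$ with $\rho(h)<\sup\rho$, and put $f(x)=\rho(hx)$. Then $f$ also satisfies (R). For $\theta\in[-\frac12,\frac12]$ and $y\in\Z$, define
\[
e_\theta(y)=\E\big[(-1)^\ell f(y-\theta-\ell)\big]=2^{-t}\sum_{j=0}^t(-1)^j\binom tj f(y-\theta-j).
\]

\emph{The gain.} The sequence $y\mapsto f(y-\theta)$ is not constant, since it is at most $\rho(h)$ at $y=0$ and tends to $\sup\rho$. Its increments tend to zero, so it is not a polynomial in $y$. Its $t$-th finite difference $2^te_\theta$ is therefore not constant.

Each $e_\theta(y)$ is continuous in $\theta$. By compactness there are $A_0$ and $c_0>0$ such that every $\theta\in[-\frac12,\frac12]$ has integers $y_+,y_-\in[-A_0,A_0]$ with
\begin{equation}\label{eq:gain}
e_\theta(y_+)-e_\theta(y_-)\ge c_0 .
\end{equation}

\emph{The price.} By (R), we can choose an integer $A\ge\max(A_0,t)$ with
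\[
t\,\big(f(A+t+1)-f(A-t)\big)\le c_0/4 .
\]
Put $\phi(c)=\E f(U-c)$. This function is even and continuous, and
\begin{equation}\label{eq:incr}
\phi(c+1)-\phi(c)=\frac{f(A+c+1)-f(A-c)}{2A+1}.
\end{equation}
The right side is nonnegative for $c\ge-\frac12$. Hence $\phi$ attains its global minimum at some $\theta\in[-\frac12,\frac12]$. Fix this $\theta$, and choose $y_\pm$ as in \eqref{eq:gain}. Summing \eqref{eq:incr} at most $t$ times gives
\[
\phi(\theta+\ell)\le\phi(\theta)+\frac{c_0}{4(2A+1)}\qquad(0\le\ell\le t).
\]

\emph{The comparison.} Given $b$, the value $Y(b)$ equals $y_-$ with probability $(1+b)/(2A+1)$ and $y_+$ with probability $(1-b)/(2A+1)$. Every other value has probability $1/(2A+1)$. Since $\E[b\mid\ell]=(-1)^\ell/2$,
\begin{equation}\label{eq:mean}
\E f\big(Y(b)-\theta-\ell\big)=\E\,\phi(\theta+\ell)-\frac{e_\theta(y_+)-e_\theta(y_-)}{2(2A+1)} .
\end{equation}
This is at most $\phi(\theta)-\gamma$ for $\gamma=c_0/(4(2A+1))$.

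\emph{The loss $\min(|x|,1)$.} Let $m\in\{t+1,t+2\}$ be odd, and take $h=1/m$ and $A=2m+1$. Then $f=1-\Delta$, where $\Delta(x)=\max(0,1-|x|/m)$. We have
\[
\sum_{y\in\Z}\Delta(y-c)=m\quad\text{for every real }c,\qquad\qquad\sum_{y\in\Z}(-1)^y\Delta(y)=\frac1m .
\]
By the first identity, $\phi$ attains its minimum throughout $[0,t]$. So we take $\theta=0$ and pay no price.

The function $e_0(y)=-\E[(-1)^\ell\Delta(y-\ell)]$ vanishes outside $-m<y<m+t$, a range of fewer than $3m$ integers. By the second identity, $\sum_y(-1)^ye_0(y)=-1/m$. Hence $|e_0(y)|\ge1/(3m^2)$ for some $y$ in this range, while $e_0(A)=0$. Take $y_+$ and $y_-$ to be $y$ and $A$ in the suitable order. Then \eqref{eq:mean} gives $\gamma=\Omega(m^{-3})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:redesc}]
Take $\nu=1/4$, and let $t$ be the least integer that is at least $8C+8$ and large enough for Lemma~\ref{lem:hybrid}. Then $t=O(C)$, and $d^C\le\sqrt N$ for large $d$. Apply Lemma~\ref{lem:gadget}, keep the notation $f,\phi$ of its proof, and put $\eps=\gamma/10$.

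Let $[z]$ denote the point of $[-A,A]$ nearest to $z$. For $|y|\le A$ we have $f(y-[z])\le f(y-z)$. Fix a step function $F(y,z)$, with rational values and breakpoints, that is within $\gamma/10$ of $f(y-[z])$ for all integers $|y|\le A$ and all real $z$.

Suppose an efficient algorithm meets the additive goal. Given a sign matrix $\Xi'$, form $Y_{ij}=Y(\Xi'_{ij})$ independently. Run the algorithm on $M=hY$ with $r=d$, stopping it at its time bound. Accept if the output $\wL$ has rank at most $\sqrt N$ and the average of $F(Y_{ij},\wL_{ij}/h)$ is below a fixed rational number in $[\phi(\theta)-0.6\gamma,\ \phi(\theta)-0.4\gamma]$. This test runs in polynomial time.

If $\Xi'$ is uniform, then $Y$ has independent uniform entries, and $\min_z\E F(U,z)\ge\phi(\theta)-\gamma/10$. By Lemma~\ref{lem:count}, the test accepts with probability $o(1)$.

If $\Xi'=\Xi$, consider
\[
L_{ij}=h(\theta+\ell_{ij})=h\sum_{l\in a_i}\big(z_j(l)+\theta/t\big).
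\]
This matrix has rank at most $d$ and entries bounded by $B$. Given the sets $a_i$, the columns of $M-L$ are independent and their entries are bounded. Each entry has the distribution appearing in Lemma~\ref{lem:gadget}. By Hoeffding's inequality, with probability $1-o(1)$,
\[
\OPT_{r,B}\le\cost(M-L)\le(\phi(\theta)-\gamma+o(1))N^2 .
\]
When the algorithm succeeds, the average of $F$ is then at most $\phi(\theta)-0.8\gamma+o(1)$. So the test accepts with probability at least $2/3-o(1)$, contradicting Lemma~\ref{lem:hybrid}.

On these inputs $\OPT_r\le\OPT_{r,B}\le f(A)N^2$. A $(1+\eps/f(A))$-approximation would therefore meet the additive goal, which proves the multiplicative claim. The last claim follows from $\gamma=\Omega(t^{-3})$.
\end{proof}

\section{Proof of Theorem~\ref{thm:sparse}}\label{app:sparse}

\begin{lemma}\label{lem:nonrigid}
Fix $\alpha_0\in(0,1)$ and put $\nu=\alpha_0/4$. Let
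\[
w=\big\lceil\sqrt{t\ln(16/\alpha_0)}\,\big\rceil,\qquad k_0=\sum_{u\le2w}\binom du\le(d+1)^{2w}.
\]
For sufficiently large $t$, with probability $1-o(1)$ we can write $\Xi=L_0+S_0$ so that:
\begin{enumerate}
\item $L_0$ has rank at most $k_0$, and its entries are bounded by a constant $c_t$ independent of $d$;
\item the rows of both matrices of singular vectors of $L_0$ have squared norm at most $2k_0/N$;
\item every row and column of $S_0$ has at most $\alpha_0N$ nonzero entries.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be a polynomial of degree at most $2w$ with $P(\ell)=(-1)^\ell$ at all integers $\ell$ satisfying $|\ell-t/2|\le w$. Put $(L_0)_{ij}=P(\ell_{ij})$ and $S_0=\Xi-L_0$.

\emph{Rank.} For $z\in\{0,1\}^d$ and a $t$-set $a$, expanding $P$ gives coefficients $\beta_u$ with
\begin{equation}\label{eq:expand}
P\Big(\sum_{l\in a}z(l)\Big)=\sum_{I\subseteq[d],\ |I|\le2w}\beta_{|I|}\,\mathbf 1[I\subseteq a]\prod_{l\in I}z(l).
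\end{equation}
So $\rank L_0\le k_0$. The entries are bounded by $c_t=\max_{0\le\ell\le t}|P(\ell)|$.

\emph{Incoherence.} Let $\mathcal F$ be the span of the functions $a\mapsto\mathbf 1[I\subseteq a]$ with $|I|\le2w$. Let $\Phi(a)$ list the values of a basis of $\mathcal F$ that is orthonormal under the uniform measure on $t$-sets. Permutations of $[d]$ preserve $\mathcal F$ and act transitively on $t$-sets. Hence $\|\Phi(a)\|^2=\dim\mathcal F\le k_0$ for every $a$.

The matrix Chernoff bound \cite{Tro12} gives $\sum_i\Phi(a_i)\Phi(a_i)^\top\succeq(N/2)\,\mathrm{Id}$, except with probability $k_0e^{-N/(8k_0)}$. This is $o(1)$ for large $t$, since $w=O(\sqrt t)$. On this event, the orthogonal projection onto $\{(g(a_i))_{i\le N}:g\in\mathcal F\}$ has diagonal entries at most $2k_0/N$. By \eqref{eq:expand}, this space contains the column space of $L_0$, so the same bound holds for the projection onto the column space.

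For the row space, repeat the argument with the polynomials of degree at most $2w$ on $\{0,1\}^d$. Coordinate flips preserve this space and act transitively on the cube.

\emph{Sparsity.} An entry of $S_0$ is nonzero only if its sign was flipped or $|\ell_{ij}-t/2|>w$. Given $a_i$, these events are independent along row $i$. Each has probability at most $\nu+2e^{-2w^2/t}\le\alpha_0/2$.

With probability $1-o(1)$, every $z_j$ has weight within $d^{2/3}$ of $d/2$. Given such a $z_j$, the events are independent along column $j$, and $\ell_{ij}$ is hypergeometric with mean $t/2+o(1)$. Hoeffding's inequality for sampling without replacement bounds the probability of each event by $\nu+2e^{-w^2/t}\le\alpha_0/2$ for large $d$.

A further use of Hoeffding's inequality and a union bound over the $2N$ rows and columns prove the third claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
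Put $\alpha_0=1/(8C)$, $\nu=\alpha_0/4$ and $m=\lceil1/\delta\rceil$. Since $w=O(\sqrt t)$, we can fix $t$ so large that Lemmas~\ref{lem:hybrid} and~\ref{lem:nonrigid} apply and $k_0^{mC}\le\sqrt N$ for large $d$.

Call $Z$ a \emph{witness} for a sign matrix $\Xi'$ if $\rank Z\le\sqrt N$ and $\Xi'_{ij}Z_{ij}\le0$ for at most $N^2/4$ entries. A witness can be checked in polynomial time. By Lemma~\ref{lem:count} with $F(y,z)=\mathbf 1[yz\le0]$, a uniform sign matrix has a witness with probability $o(1)$. By Lemma~\ref{lem:hybrid}, it now suffices to show that either algorithm finds a witness for $\Xi$ whenever it succeeds and the conclusions of Lemma~\ref{lem:nonrigid} hold.

(a) Let $b=k_0^{m-1}$, and let $M$ be block diagonal with $b$ copies of $\Xi$. Put
\[
n=bN,\qquad r=bk_0=k_0^m,\qquad\alpha=\alpha_0/b .
\]
Then $\alpha\le r^{-1+1/m}\le r^{-1+\delta}$. Let $L^*$ and $S^*$ be block diagonal with $b$ copies of $L_0$ and $S_0$. They satisfy (L) with $\mu=\sqrt2$, because $2k_0/N=2r/n$. They satisfy (S), because $\alpha_0N=\alpha n$.

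A successful output has $\|\wS\|_0\le C\alpha n^2=bN^2/8$. So $\wS$ has at most $N^2/8$ nonzero entries in some diagonal block. Wherever $\wS$ vanishes in that block, $\wL$ is at distance less than $1$ from $\Xi$, and so has the same sign. That block of $\wL$ has rank at most $r^C\le\sqrt N$, so it is a witness.

(b) By (F) and monotonicity, there is an integer $\lambda$, independent of $d$, with $\rho(\lambda)>0$ and $\rho((1+c_t)\lambda)\le2\rho(\lambda)$. Take $M=\lambda\Xi$ and $r=k_0$. The matrix $\lambda L_0$ shows that $\OPT_r\le2\alpha_0\rho(\lambda)N^2$. A successful output therefore has cost at most $\rho(\lambda)N^2/4$. Each entry with $\Xi_{ij}\wL_{ij}\le0$ costs at least $\rho(\lambda)$, and $\rank\wL\le r^C\le\sqrt N$. So $\wL$ is a witness.
\end{proof}

\begin{thebibliography}{KMOW17}

\bibitem[ABH26]{ABH26} P.~Anderson, A.~Bakshi, and S.~B. Hopkins. Entrywise low-rank approximation and matrix $p\to q$ norms via global correlation rounding. arXiv:2604.22699, 2026.

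\bibitem[ABW10]{ABW10} B.~Applebaum, B.~Barak, and A.~Wigderson. Public-key cryptography from different assumptions. In \emph{STOC}, 2010.

\bibitem[AK19]{AK19} B.~Applebaum and E.~Kachlon. Sampling graphs without forbidden subgraphs and unbalanced expanders with negligible error. In \emph{FOCS}, 2019.

\bibitem[Ale03]{Ale03} M.~Alekhnovich. More on average case vs approximation complexity. In \emph{FOCS}, 2003.

\bibitem[AW17]{AW17} J.~Alman and R.~Williams. Probabilistic rank and matrix rigidity. In \emph{STOC}, 2017.

\bibitem[BBB$^+$19]{BBB19} F.~Ban, V.~Bhattiprolu, K.~Bringmann, P.~Kolev, E.~Lee, and D.~P. Woodruff. A PTAS for $\ell_p$-low rank approximation. In \emph{SODA}, 2019.

\bibitem[BKW17]{BKW17} K.~Bringmann, P.~Kolev, and D.~P. Woodruff. Approximation algorithms for $\ell_0$-low rank approximation. In \emph{NIPS}, 2017.

\bibitem[BRW21]{BRW21} A.~Bhaskara, A.~K. Ruwanpathirana, and M.~Wijewardena. Additive error guarantees for weighted low rank approximation. In \emph{ICML}, 2021.

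\bibitem[CFG$^+$24]{CFG24} V.~Cohen-Addad, C.~Fan, S.~Ghoshal, E.~Lee, A.~de~Mesmay, A.~Newman, and T.~C. Wang. A PTAS for $\ell_0$-low rank approximation: Solving dense CSPs over reals. In \emph{SODA}, 2024.

\bibitem[CFMY21]{CFMY21} Y.~Chen, J.~Fan, C.~Ma, and Y.~Yan. Bridging convex and nonconvex optimization in robust PCA: Noise, outliers and missing data. \emph{Annals of Statistics}, 49(5), 2021.

\bibitem[CLMW11]{CLMW11} E.~J. Cand\`es, X.~Li, Y.~Ma, and J.~Wright. Robust principal component analysis? \emph{J. ACM}, 58(3), 2011.

\bibitem[CSPW11]{CSPW11} V.~Chandrasekaran, S.~Sanghavi, P.~A. Parrilo, and A.~S. Willsky. Rank-sparsity incoherence for matrix decomposition. \emph{SIAM J. Optimization}, 21(2), 2011.

\bibitem[Dan16]{Dan16} A.~Daniely. Complexity theoretic limitations on learning halfspaces. In \emph{STOC}, 2016.

\bibitem[GV18]{GV18} N.~Gillis and S.~A. Vavasis. On the complexity of robust PCA and $\ell_1$-norm low-rank matrix approximation. \emph{Mathematics of Operations Research}, 43(4), 2018.

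\bibitem[HKZ11]{HKZ11} D.~Hsu, S.~M. Kakade, and T.~Zhang. Robust matrix decomposition with sparse corruptions. \emph{IEEE Trans. Information Theory}, 57(11), 2011.

\bibitem[KMOW17]{KMOW17} P.~K. Kothari, R.~Mori, R.~O'Donnell, and D.~Witmer. Sum of squares lower bounds for refuting any CSP. In \emph{STOC}, 2017.

\bibitem[MW21]{MW21} A.~V. Mahankali and D.~P. Woodruff. Optimal $\ell_1$ column subset selection and a fast PTAS for low rank approximation. In \emph{SODA}, 2021.

\bibitem[NNS$^+$14]{NNS14} P.~Netrapalli, U.~N. Niranjan, S.~Sanghavi, A.~Anandkumar, and P.~Jain. Non-convex robust PCA. In \emph{NIPS}, 2014. arXiv:1410.7660.

\bibitem[PCBC10]{PCBC10} T.~Pock, D.~Cremers, H.~Bischof, and A.~Chambolle. Global solutions of variational models with convex regularization. \emph{SIAM J. Imaging Sciences}, 3(4), 2010.

\bibitem[PR93]{PR93} R.~Pollack and M.-F. Roy. On the number of cells defined by a set of polynomials. \emph{C. R. Acad. Sci. Paris}, 316, 1993.

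\bibitem[RR97]{RR97} A.~A. Razborov and S.~Rudich. Natural proofs. \emph{J. Computer and System Sciences}, 55(1), 1997.

\bibitem[SAJ04]{SAJ04} N.~Srebro, N.~Alon, and T.~Jaakkola. Generalization error bounds for collaborative prediction with low-rank matrices. In \emph{NIPS}, 2004.

\bibitem[SSS11]{SSS11} S.~Shalev-Shwartz, O.~Shamir, and K.~Sridharan. Learning kernel-based halfspaces with the 0-1 loss. \emph{SIAM J. Computing}, 40(6), 2011.

\bibitem[SWZ17]{SWZ17} Z.~Song, D.~P. Woodruff, and P.~Zhong. Low rank approximation with entrywise $\ell_1$-norm error. In \emph{STOC}, 2017.

\bibitem[SWZ19a]{SWZ19a} Z.~Song, D.~P. Woodruff, and P.~Zhong. Towards a zero-one law for column subset selection. In \emph{NeurIPS}, 2019.

\bibitem[SWZ19b]{SWZ19b} Z.~Song, D.~P. Woodruff, and P.~Zhong. Relative error tensor low rank approximation. In \emph{SODA}, 2019.

\bibitem[Tro12]{Tro12} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Foundations of Computational Mathematics}, 12(4), 2012.

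\bibitem[War68]{War68} H.~E. Warren. Lower bounds for approximation by nonlinear manifolds. \emph{Trans. Amer. Math. Soc.}, 133, 1968.

\bibitem[WY23]{WY23} D.~P. Woodruff and T.~Yasuda. New subset selection algorithms for low rank approximation: Offline and online. In \emph{STOC}, 2023.

\bibitem[YPCC16]{YPCC16} X.~Yi, D.~Park, Y.~Chen, and C.~Caramanis. Fast algorithms for robust PCA via gradient descent. In \emph{NIPS}, 2016.

\end{thebibliography}
\end{document}
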